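\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Li}{Li}
\def\cZ{{\cal Z}}\def\cD{{\cal D}}\def\cE{{\cal E}}\def\cQ{{\cal Q}}

\begin{document}

\centerline{\Large Non-stationary difference equation and spectral determinants}
\smallskip
\centerline{\Large of higher genus mirror curves}

\vspace{4ex}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{ABSTRACT}
\bigskip

{\footnotesize
The quantized mirror curve of a toric Calabi-Yau threefold has a Fredholm determinant, which is an entire function of the moduli. Grassi, Hatsuda and Mari\~no in genus one, and Codesido, Grassi and Mari\~no in higher genus, conjectured an exact formula for it in terms of two limits of the refined topological string. We prove this formula for the geometries of $SU(N)$ gauge theory with $N_f$ flavours and Chern-Simons level $k$, where $|k|+N_f/2<N$. They include curves of every genus. The masses are arbitrary real numbers and $\hbar/2\pi$ is any positive Diophantine number, so almost every $\hbar>0$ is allowed. Instanton counting is tied to the spectral problem by a non-stationary difference equation, whose stationary limit supplies both the solutions of the quantum curve and the free energy.
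}

\section{Introduction}

The Heisenberg relation $[x,y]=i\hbar$ turns a Laurent polynomial in $e^x,e^y$ into a difference operator on the real line. The simplest interesting example,
\begin{align}
e^{y}+e^{-y}+e^{x}+e^{-x},
\end{align}
is the Hamiltonian of the two-particle relativistic Toda chain. In string theory the Laurent polynomial defines the mirror curve of a toric Calabi-Yau threefold, here local ${\mathbb P}^1\times{\mathbb P}^1$, and its quantization governs open string amplitudes \cite{ADKMV,ACDKV}. In analysis these operators are notable for having inverses of trace class \cite{KM,LST}. A curve with moduli $\kappa_1,\kappa_2,\ldots$, whose number is the genus, thus produces an entire function: the spectral determinant $\Xi(\kappa)$.

The topological string/spectral theory (TS/ST) conjecture, proposed in \cite{GHM} on the basis of \cite{HMMO} and extended to higher genus in \cite{CGM}, expresses this function through enumerative invariants:
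\begin{align}
\Xi(\kappa)=\mbox{const}\ \sum_{n_1,n_2,\ldots\in{\mathbb Z}}\exp J(\log\kappa+2\pi i n).
\label{Intro}
\end{align}
The grand potential $J$ has two ingredients. One is the Nekrasov-Shatashvili (NS) free energy \cite{NS} at coupling $\hbar$, and the other is the ordinary topological string free energy at coupling $4\pi^2/\hbar$.

Several limits and consequences of (\ref{Intro}) are established. In a four-dimensional scaling limit with $\hbar\to\infty$ it was proved for local ${\mathbb P}^1\times{\mathbb P}^1$ in \cite{BGT1}. The same limit for the higher genus geometries $Y^{N,0}$ was formulated in \cite{BGT2} and proved in \cite{GGH}, which is the closest earlier result to ours. Consequences for periods are proved in \cite{DKS}, four-dimensional quantization conditions are derived in \cite{BGR}, and a formal relation between the two ingredients of $J$ is proved in \cite{FGZ}. We know of no proof of (\ref{Intro}) itself at generic finite $\hbar$ for a curve of genus greater than one. The goal of this paper is to give one, for a family containing curves of all genera. The precise statement is Theorem 8. It does not cover rational or Liouville values of $\hbar/2\pi$, nor all Newton polygons.

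One step, the identification of the NS free energy, uses a viewpoint of Shakirov \cite{Sh}, who mentions TS/ST as a possible application but does not treat it. The quantum curve should be viewed as the stationary limit $t\to1$ of an exact equation for a surface defect, in which the second equivariant parameter $t$ is a step in time, $\Lambda\mapsto t\Lambda$, and $\Lambda$ counts instantons. His equation, proved in general in \cite{AHK}, concerns $SU(2)$ and closes on one function. We use an equation that holds in any rank and closes on a family of wavefunctions; its derivation is of the Dyson-Schwinger type \cite{NekDS}. Its stationary limit gives two solutions of the quantum curve, and the time step identifies the NS free energy with their asymptotics. These solutions have poles. Removing the poles is a linear problem, and its determinant turns out to contain both the ordinary topological string and the sum over $n$.

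Other steps also have precedents. Pairs of solutions with proportional residues go back to Pasquier and Gaudin \cite{PG}, with relativistic versions in \cite{KS,BKP}. The dilogarithmic formula for the NS free energy is a form of the Yang functional of \cite{NS,KT,MY}. The shape of the resolvent is modelled on Faddeev and Takhtajan \cite{FT}. The removal of poles is a discrete Riemann-Hilbert problem in the sense of Borodin \cite{Bor}, and we vary its determinant as one does for isomonodromic tau functions \cite{Ber}. Expansions of determinants into Nekrasov functions appear in \cite{NO,GL}. We prove the versions that we need.

\section{Spectral determinants and Nekrasov functions}

Fix integers $N\geq2$, $N_f\geq0$, a level $k\in N_f/2+{\mathbb Z}$ with $|k|+N_f/2<N$, and real mass parameters $c,m_1,\ldots,m_{N_f}$. Let $\hbar>0$ and put
\begin{align*}
h=i\hbar,\quad q=e^h,\quad g=4\pi^2/\hbar,\quad X=e^x,\quad \phi^\sharp(x)=\phi(x+h),\quad \phi^\flat(x)=\phi(x-h).
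\end{align*}
A prime denotes $\partial_x$, and $C$ denotes various positive constants. We assume that $\hbar/2\pi$ is \emph{Diophantine}: $|1-q^n|\geq C^{-1}n^{-C}$ for all $n\geq1$. The same then holds with $e^{ig}$ in place of $q$. As observed in \cite{HL}, Euler's identity $\sum_n z^n/(q;q)_n=\exp\sum_n z^n/(n(1-q^n))$ gives
\begin{align}
|(q;q)_n|^{-1}\leq C^n,\qquad |(e^{ig};e^{ig})_n|^{-1}\leq C^n .
\label{Poch}
\end{align}

\paragraph{Definition 1.} Let $y=-i\hbar\partial_x$ and
\begin{align}
O=e^{-y}+e^{y/2}M(x)e^{y/2}+U(x),\qquad M(x)=\prod_{l=1}^{N_f}2\cosh\frac{x-m_l}{2},\\
U(x)=e^{(k-N)x/2}\big(e^cX^N+\kappa_1X^{N-1}+\ldots+\kappa_{N-1}X+e^c\big).
\end{align}
For $\kappa_j\geq0$, this is the positive self-adjoint operator on $L^2({\mathbb R})$ defined by the closed form $\|e^{-y/2}\phi\|^2+\|M^{1/2}e^{y/2}\phi\|^2+\|U^{1/2}\phi\|^2$, on the domain where all three terms are finite. Let $O_0$ be its value at $\kappa=0$, and $V_j=\partial U/\partial\kappa_j$. The \emph{spectral determinant} of \cite{CGM}, written symmetrically, is
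\begin{align}
\Xi(\kappa)=\det\Big(1+\sum_{j=1}^{N-1}\kappa_j\,O_0^{-1/2}V_jO_0^{-1/2}\Big).
\label{Xi}
\end{align}
The operators in the sum are of trace class by Proposition 21, so $\Xi$ is entire.

\paragraph{Remark 2.} Fractional exponents can be removed by a substitution $y\to y+\mbox{const}\cdot x$ and an overall monomial, which are the equivalences allowed in \cite{CGM}. The Newton polygon then has three rows and $N-1$ interior points. The inequality on $k$ says that both ends of the middle row are vertices. Any factor of $M$ can be moved to the other outer row by conjugating with the unimodular function $S(x-m_l)$ of Definition 16, which does not change $\Xi$. Thus every polygon of width two whose middle row ends in two vertices is included. For $N_f=0$ these are the geometries $Y^{N,k}$ with $|k|<N$.

\paragraph{Definition 3.} Let $a_1>\ldots>a_N$ satisfy $\sum a_j=0$. Put $a_{ij}=a_i-a_j$, $m_{jl}=|a_j-m_l|$ and
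\begin{align*}
T(x)=2c+kx+\sum_i|x-a_i|-\frac12\sum_l|x-m_l| .
\end{align*}
The numbers $a_{j,j+1}$, $T(a_j)$ and $m_{jl}$ are K\"ahler parameters. The \emph{large radius region} $\cD_L$ is given by $a_{j,j+1}>L$ and $T(a_j)>L$ for all $j$. For fixed $c,m$ it is convex, and it is non-empty because $T(a_j)\geq(N-|k|-N_f/2)|a_j|-\mbox{const}$. Complex parameters are said to lie in $\cD_L$ if their real parts do, and then $m_{jl}=\pm(a_j-m_l)$ is taken with positive real part. Let
\begin{align}
P(x)=e^{c+kx/2}\prod_{j=1}^N2\cosh\frac{x-a_j}{2},\qquad f(x)=\frac{M(x+h/2)}{P(x)P(x+h)},\qquad A_j=-e^{a_j}.
\end{align}
The function $f$ is rational in $X$, vanishes at $X=0,\infty$, and has poles at $A_j$ and $A_j/q$. Since $T$ is concave away from the $a_j$ and tends to $+\infty$ at both ends, it attains its minimum at some $a_j$. Hence in $\cD_L$
\begin{align}
|f(x)|\leq Ce^{-L}\qquad\mbox{if}\quad|{\rm Re}(x-a_j)|\geq1\ \mbox{ for all }j .
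\label{fbound}
\end{align}

\paragraph{Definition 4.} The substitution $\psi^\sharp/\psi=-PR$ turns $O\psi=0$ into the case $\Lambda=1$ of
\begin{align}
R+\Lambda\frac{f^\flat}{R^\flat}=\frac UP,\qquad\mbox{where}\quad\frac UP=1+\sum_{j=1}^N\frac{z_jX}{X-A_j},\quad\sum_j z_j=0 .
\label{Riccati}
\end{align}
There are unique power series $z_j=O(\Lambda)$ and $R=1+O(\Lambda)$ for which $\log R$ has zero mean on the circles $|X|=\mbox{const}$ in each annulus $|A_{j+1}|<|X|<|A_j|$. Indeed, at each order this mean is $z_{j+1}+\ldots+z_N$ plus known terms. The condition says that the partial sums of the $a_j$ are, up to constants, the quantum A-periods of \cite{ACDKV}. At $\Lambda=1$ it defines the \emph{quantum mirror map} $\kappa=\kappa(a)$.

\paragraph{Definition 5.} Let $q=e^{\epsilon_1}$ and $t=e^{\epsilon_2}$ be independent for the moment, with $|q|,|t|<1$, and put $\epsilon=\epsilon_1+\epsilon_2$. The \emph{Nekrasov function} is the formal series
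\begin{align}
\cZ(a,m,c,\Lambda;\epsilon_1,\epsilon_2)=\sum_{n\geq0}\frac{\Lambda^n}{n!}\Big(\frac{1-qt}{(1-q)(1-t)}\Big)^n\oint\prod_{i=1}^n\frac{f_t(\chi_i)\,d\chi_i}{2\pi i\chi_i}\prod_{i\neq i'}\zeta(\chi_i/\chi_{i'}),
\label{Nek}\\
f_t(X)=\frac{M(x+\epsilon/2)}{P(x)P(x+\epsilon)},\qquad\zeta(z)=\frac{(1-z)(1-qtz)}{(1-qz)(1-tz)} .\nonumber
\end{align}
The contour is a circle about $0$ with the points $A_j$ inside and $A_j/qt$ outside. There is no contribution from the origin, since $f_t(0)=0$ and $\zeta$ is bounded at $0$ and $\infty$.

We use the standard evaluation of this integral by iterated residues \cite{MNS,Nek,FML}. It gives $\cZ=\sum_\lambda\Lambda^{|\lambda|}\cZ_\lambda$, where $\lambda$ runs over $N$-tuples of partitions, the box $(i,i')$ of the $j$-th partition sits at $\chi_\square=A_jq^{i'-1}t^{i-1}$, and $\cZ_\varnothing=1$. Since $\zeta(1/z)=\zeta(z/qt)$, the residue that adds one box is
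\begin{align}
\frac{\cZ_{\lambda+\square}}{\cZ_\lambda}=\frac{1-qt}{(1-q)(1-t)}\ \frac{M(x+\epsilon/2)}{P_\lambda'(x)P_\lambda(x+\epsilon)}\bigg|_{X=\chi_\square},\qquad P_\lambda(x)=\frac{P(x)}{\prod_{\square'\in\lambda}\zeta(\chi_{\square'}/X)} .
\label{Box}
\end{align}
This defines the coefficients for all generic parameters. Together with its classical and one-loop factors, $\cZ$ is the refined topological string partition function of our geometry \cite{IKP,IKV,Taki}, and we take it as the definition of the latter.

\paragraph{Definition 6.} Let a tilde over a parameter denote multiplication by $2\pi/\hbar$. The two free energies are
\begin{align}
F^{\rm NS}={}&\frac1\hbar\Big(c\sum_ja_j^2+\frac k6\sum_ja_j^3+\frac16\sum_{i<j}a_{ij}^3-\frac1{12}\sum_{j,l}m_{jl}^3\Big)-\hbar\Big(\frac1{12}\sum_{i<j}a_{ij}+\frac1{48}\sum_{j,l}m_{jl}\Big)\nonumber\\
&+\sum_{n\geq1}\frac{\sum_{j,l}e^{-nm_{jl}}-2\cos(n\hbar/2)\sum_{i<j}e^{-na_{ij}}}{2n^2\sin(n\hbar/2)}+i\Phi,\\
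F^{\rm GV}={}&\sum_{n\geq1}\frac{(-1)^n\sum_{j,l}e^{-n\tilde m_{jl}}-2\sum_{i<j}e^{-n\tilde a_{ij}}}{4n\sin^2(ng/2)}+\log\tilde\cZ,
\end{align}
where
\begin{align}
\Phi=\lim_{\epsilon_2\to0}\epsilon_2\log\cZ(a,m,c,\Lambda;h,\epsilon_2),\qquad\tilde\cZ(a)=\cZ\big(\tilde a,\tilde m+\pi i,\tilde c,e^{\pi i(N+k)};ig,-ig\big).
\label{Limits}
\end{align}
The limit is taken in each order of $\Lambda$, and then $\Lambda=1$. The phases in $F^{\rm GV}$ are the B-field of \cite{HMMO}. The \emph{grand potential} is
\begin{align}
J=\frac{(\cE-1)F^{\rm NS}}{2\pi}+\frac{2\pi}{\hbar}\Big(\frac1{12}\sum_{i<j}a_{ij}-\frac1{24}\sum_{j,l}m_{jl}\Big)+F^{\rm GV},\qquad
\cE=\sum_ja_j\partial_{a_j}+\sum_lm_l\partial_{m_l}+c\partial_c+\hbar\partial_\hbar .
\end{align}
In terms of K\"ahler parameters $t_i$, the first term is the usual $\frac{t_i}{2\pi}\partial_{t_i}F^{\rm NS}+\frac{\hbar^2}{2\pi}\partial_\hbar(F^{\rm NS}/\hbar)$, with derivatives taken termwise.

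\paragraph{Conjecture 7. \cite{GHM,CGM}} There is a constant $A=A(c,m,\hbar)$, independent of $a$, such that at large radius
\begin{align}
\Xi\big(\kappa(a)\big)=e^{A}\sum_{n\in{\mathbb Z}^N,\ \sum n_j=0}\exp J(a+2\pi in).
\label{Main}
\end{align}
The shifts of $a$ are precisely the shifts of $\log\kappa$ in (\ref{Intro}), by (\ref{kappa}) below.

\paragraph{Theorem 8.} \emph{Conjecture 7 holds whenever $\hbar/2\pi$ is Diophantine. More precisely, there is $L=L(\hbar,N,N_f,k)$ with the following property. For all real $c,m$ and all complex $a$ in $\cD_L$ with ${\rm Re}\,a_j\neq m_l$, the series $\kappa(a)$, $J(a)$ and the sum over $n$ converge absolutely, and (\ref{Main}) is true.}

\paragraph{Remark 9.} Since $\Xi$ is entire and $\Xi(0)=1$, the theorem determines it everywhere. For $N=2$ the geometries include local ${\mathbb F}_0$, ${\mathbb F}_1$ and the blowups of ${\mathbb P}^2$ at two and three points. As a check of conventions, for $N=2$ and $N_f=k=c=0$ the polynomial part of $J$ is $\frac{2a_1^3}{3\pi\hbar}+\big(\frac{\pi}{3\hbar}-\frac{\hbar}{12\pi}\big)a_1$, as in \cite{GHM}. The proof of the theorem occupies the next two sections.

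\section{Non-stationary difference equation}

Until Proposition 15 all identities are between formal series in $\Lambda$, and $q=e^h$ is a free parameter for which the points $A_jq^n$ are distinct.

\paragraph{Definition 10.} Let $H(X)=\prod_i(X-t\chi_i)/(X-\chi_i)$. Let $G=\prod_bH(X_b)^{\pm1}$ be a finite product with no pole on the contour, and write it as $G=\prod_iG_1(\chi_i)$. The \emph{wavefunction} $\Psi[G](\Lambda)$ is the series (\ref{Nek}) with $G$ inserted under the integral. In particular $\Psi[1]=\cZ$. Since $H(0)=t^n$, an insertion at the origin is a step in time:
\begin{align}
\Psi[H(0)G](\Lambda)=\Psi[G](t\Lambda).
\label{Time}
\end{align}

\paragraph{Proposition 11.} The wavefunctions satisfy
\begin{align}
\Psi[H(X)G]=\Psi[G]+\Lambda\,\frac{1-qt}{1-q}\oint\frac{d\chi}{2\pi i}\ \frac{f_t(\chi)G_1(\chi)}{X-\chi}\ \Psi\Big[G\,\frac{H(\chi/q)H(t\chi)}{H(qt\chi)}\Big].
\label{NonStat}
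\end{align}
At $X=0$ this is a non-stationary equation: it expresses the wavefunctions at $t\Lambda$ through those at $\Lambda$.

\paragraph{Proof.} Insert the partial fraction expansion
\begin{align*}
H(X)=1+\sum_i\frac{(1-t)\chi_i}{X-\chi_i}\prod_{i'\neq i}\frac{\chi_i-t\chi_{i'}}{\chi_i-\chi_{i'}} .
\end{align*}
By symmetry the $n$ terms of the sum contribute equally. Call the distinguished variable $\chi$. Each remaining variable $\chi'$ acquires the factor
\begin{align*}
\frac{\chi-t\chi'}{\chi-\chi'}\,\zeta(\chi'/\chi)\,\zeta(\chi/\chi')=\frac{\chi-qt\chi'}{\chi-q\chi'}\cdot\frac{\chi-\chi'}{t\chi-\chi'}\cdot\frac{qt\chi-\chi'}{q\chi-\chi'},
\end{align*}
and the product of these factors is $H(\chi/q)H(t\chi)/H(qt\chi)$. \qed

\medskip
The stationary limit of (\ref{NonStat}) will be the following first order relation.

\paragraph{Proposition 12.} There are unique series $K_\pm=1+O(\Lambda)$, with coefficients rational in $X$ and having poles only at $A_jq^{\pm n}$, $n\geq1$, such that $K_+|_{X=\infty}=1$ and
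\begin{align}
K_+^\sharp K_--\Lambda fK_+K_-^\sharp=1 .
\label{W}
\end{align}
The coefficient of $\Lambda^d$ has only simple poles, with $n\leq d$. The potential $U$ of Definition 4 satisfies
\begin{align}
\frac UP=\frac{K_+^\sharp+\Lambda f^\flat K_+^\flat}{K_+}=\frac{K_-^\flat+\Lambda fK_-^\sharp}{K_-},\qquad R=\frac{K_+^\sharp}{K_+}.
\label{Baxter}
\end{align}
For real $a,m,c,\hbar,\Lambda$ one has $K_-(x)=\overline{K_+(\bar x)}$, and $U$ is real.

\paragraph{Proof.} In order $d$, equation (\ref{W}) prescribes the sum of the coefficients of $K_+^\sharp$ and $K_-$. The first may have poles at $A_jq^n$ with $n\geq0$, and the second with $n<0$. Partial fractions determine them uniquely.

Near a point with $n\geq0$ the series $K_-$ and $K_-^\sharp$ are regular and invertible, and $K_+^\sharp=(1+\Lambda fK_+K_-^\sharp)/K_-$. As $f$ and $K_+$ have no common pole, the claim about the poles of $K_+$ follows by induction on $d$. The argument for $K_-$ is the same.

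Subtracting from (\ref{W}) its shift by $-h$ shows that the two expressions for $U/P$ in (\ref{Baxter}) agree. The first has poles only with $n\geq0$ and the second only with $n\leq0$. The poles with $n=0$ are simple, and the value at $X=0,\infty$ is $1$. So the common value has the form (\ref{Riccati}). Also $\log K_+^\sharp-\log K_+$ has zero mean on the circles of Definition 4, and uniqueness in that definition gives (\ref{Baxter}). The last claim follows from $\overline{f(\bar x)}=f^\flat(x)$ and uniqueness. \qed

\medskip
We write
\begin{align*}
\ell_\pm=\log K_\pm,\qquad\ell_0=\ell_+|_{X=0},\qquad\xi_j=\frac{K_-}{K_+}\Big|_{X=A_j},\qquad Y=\Lambda fK_+K_-^\sharp,\qquad\rho=\log(1+Y)=\ell_+^\sharp+\ell_- .
\end{align*}

\paragraph{Proposition 13.} The limit $\Phi$ in (\ref{Limits}) exists, and $\Lambda\partial_\Lambda\Phi=\ell_0$.

\paragraph{Proof.} In each order this is a statement about rational functions. We may therefore take $|q|<1$, with the contour separating the $A_j$ from the $A_j/q$, and let $t$ increase to $1$. Define $H_*=K_+^\sharp$ outside the contour and $H_*=1/K_-$ inside. Divide (\ref{W}) by $K_-$ and apply Cauchy's formula on a circle just inside the contour:
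\begin{align}
H_*(X)=1+\Lambda\oint\frac{d\chi}{2\pi i}\ \frac{f(\chi)}{X-\chi}\ \frac{H_*(\chi/q)H_*(\chi)}{H_*(q\chi)} .
\label{Stat}
\end{align}
We claim that each coefficient of $\Psi[G]/\cZ$ tends to that of $\prod_bH_*(X_b)^{\pm1}$, locally uniformly for $X_b$ off the contour.

Divide (\ref{NonStat}) by $\cZ$ and move the $\chi$-circle slightly inwards, which crosses no singularity. The points $\chi/q$, $t\chi$, $qt\chi$ then stay away from the contour, and $G_1\to1$. If the claim holds in orders below $d$, the last term of (\ref{NonStat}) converges in order $d$. By (\ref{Stat}) its limit is the coefficient of $(H_*(X)-1)\prod_bH_*(X_b)^{\pm1}$. So in order $d$ the claim holds for $H(X)G$ if and only if it holds for $G$. It holds for $G=1$, hence for all $G$.

Now (\ref{Time}) gives $\cZ(t\Lambda)/\cZ(\Lambda)\to H_*(0)=e^{\ell_0}$, where we used (\ref{W}) at $X=0$. Take logarithms and use $t^d-1\sim d\epsilon_2$. \qed

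\medskip
Let $\langle\phi\rangle$ denote the sum of residues of $\phi\,dx$ at the points $a_j+\pi i+nh$ with $n\geq0$. We use two rules. For $\phi$ rational in $X$, the sum of all residues in one period is $\phi|_{X=\infty}-\phi|_{X=0}$. Also $\langle\phi^\sharp\rangle=\langle\phi\rangle-\sum_j\Res_{a_j+\pi i}\phi$. From now on $v=\log f$, and $\delta$ is the derivative along a real vector $\delta a$ with $\sum\delta a_j=0$, at fixed $x,m,c,\hbar$.

\paragraph{Lemma 14.} One has $\Phi=\langle\Li_2(-Y)+\ell_+\ell_-\rangle-\ell_0^2/2$, and
\begin{align}
\cE\Phi=-\langle\rho\,\cE v\rangle-h\langle\ell_+\ell_-'\rangle,\qquad\delta\Phi=-\sum_j\delta a_j\log\xi_j .
\label{dPhi}
\end{align}

\paragraph{Proof.} Call the proposed expression $\Phi_*$, and let $d$ be the differential in all parameters at fixed $x$. Then $d\Li_2(-Y)=-\rho\,d(\log\Lambda+v+\ell_++\ell_-^\sharp)$. The two rules give
\begin{align*}
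\langle\rho\,d\ell_+\rangle=-\ell_0\,d\ell_0+\langle\ell_-\,d\ell_+\rangle,\qquad\langle\rho\,d(\ell_-^\sharp)\rangle=\langle\ell_+\,d\ell_-\rangle+\langle\ell_+\ell_-'\rangle\,dh,\qquad\langle\rho\rangle=-\ell_0 .
\end{align*}
Therefore $d\Phi_*=\ell_0\,d\log\Lambda-\langle\rho\,dv\rangle-\langle\ell_+\ell_-'\rangle\,dh$. By Proposition 13, $\Phi_*=\Phi$, and the formula for $\cE\Phi$ follows.

Next, $-\delta v=\phi+\phi^\sharp$ with $\phi=\delta\log P$. This function vanishes at $X=0,\infty$ and has residue $-\delta a_j$ at $X=A_j$. Hence $\langle\rho\phi\rangle=-\sum\delta a_j\,\ell_-|_{X=A_j}$ and $\langle\rho\phi^\sharp\rangle=\sum\delta a_j\,\ell_+|_{X=A_j}$. \qed

\paragraph{Proposition 15.} Let $\hbar/2\pi$ be Diophantine and $L$ large. For complex parameters in $\cD_L$,
\begin{align}
K_\pm=\prod_{j=1}^N\Big(1+\sum_{d\geq1}\Lambda^d\sum_{n=1}^d\gamma^\pm_{j,d,n}\,\frac{A_jq^{\pm n}}{X-A_jq^{\pm n}}\Big).
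\label{Kseries}
\end{align}
The numbers $\gamma^\pm_{j,d,n}$ and the coefficients of $\Lambda^d$ in $z_j$ and $\Phi$ are bounded by $(Ce^{-L})^d$, with $C$ independent of $L,a,m,c$. Their derivatives of any fixed order in $a,m,c,\hbar$ obey bounds of the same form.

\paragraph{Proof.} Fix $d$ and let $\hbar$ vary in a complex disc of radius $C^{-1}d^{-C}$. We choose it so small that $|q|^{\pm(d+1)}\leq e^{1/2}$ and that the Diophantine bound, hence also (\ref{Poch}) for $q$, persists for $n\leq d$. We prove the estimates of order at most $d$ uniformly on this disc. The estimates for derivatives then follow from Cauchy's inequality.

Modulo $\Lambda^{d+1}$, the series $R$ is the finite continued fraction $\hat R$ obtained by iterating (\ref{Riccati}) $d$ times. Regard $z$ as independent. If $|z|$ and $|\Lambda|e^{-L}$ are below a small constant, (\ref{fbound}) gives $|\hat R-1|\leq1/2$ on the set where all $|{\rm Re}(x-a_j)|\geq2$. The $N-1$ means of $\log\hat R$ are thus bounded holomorphic functions on a fixed polydisc in $(z,\Lambda e^{-L})$. They vanish at the origin, where their differential in $z$ is the invertible map of partial sums. The implicit function theorem gives $z(\Lambda)$ for $|\Lambda|\leq e^L/C$. Hence for $d'\leq d$ the coefficients of $\Lambda^{d'}$ in $z_j$, and in $\log R$ on that set, are at most $(Ce^{-L})^{d'}$.

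Write $\ell_+=\sum_j\ell^{(j)}$, where $\ell^{(j)}$ collects the polar parts in $X$ at the points $A_jq^n$. Then $\ell^{(j)\sharp}-\ell^{(j)}$ is the corresponding part of $\log R$, given by a Cauchy integral over the two circles ${\rm Re}(x-a_j)=\pm2$. Expand at $X=\infty$ and divide by $q^{-n}-1$. For $d',n\leq d$, the coefficient of $\Lambda^{d'}(A_j/X)^n$ in $\ell^{(j)}$ is at most $(Ce^{-L})^{d'}C^n$. A bound of the same form follows for $\exp\ell^{(j)}$.

The other factors of $K_+$ are regular and invertible at $A_jq^n$. So, by Proposition 12, the coefficient of $\Lambda^d$ in $\exp\ell^{(j)}$ becomes a polynomial of degree at most $d$ in $A_j/X$ after multiplication by $\prod_{n=1}^d(1-q^nA_j/X)$. Its coefficients are at most $(Ce^{-L})^d$ by what was just proved. Evaluating at $X=A_jq^n$ and using (\ref{Poch}) bounds $\gamma^+_{j,d,n}$. The same argument applies to $K_-$. Finally, the bound for $K_+|_{X=0}$ gives one for $\ell_0$, and so for $\Phi$. \qed

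\medskip
We now take $L$ large and set $\Lambda=1$, except where coefficients in $\Lambda$ are discussed. Extracting the coefficient $\kappa_j$ of $U$ on the circle halfway between $|A_j|$ and $|A_{j+1}|$ gives
\begin{align}
\kappa_j(a)=e^{c+a_1+\ldots+a_j}\big(1+O(e^{-L/2})\big),
\label{kappa}
\end{align}
where the last factor is invariant under $a\to a+2\pi in$. In particular $\kappa_j>0$ for real $a$.

\section{Solution of the spectral problem}

In this section the parameters lie in $\cD_L$ and ${\rm Re}\,a_j\neq m_l$. They are real unless stated otherwise.

\paragraph{Definition 16.} Let $\int_\pm=\int_{{\mathbb R}+i0}+\int_{{\mathbb R}-i0}$ and
\begin{align}
\log S(x)=\frac18\int_\pm\frac{e^{ipx}\,dp}{p\,\sinh(\hbar p/2)\sinh\pi p},\qquad\Theta(x)=-\frac1{16}\int_\pm\frac{e^{ipx}\,dp}{p\,\sinh(\hbar p/2)\sinh^2\pi p}.
\label{STheta}
\end{align}
Here $S$ is the hyperbolic gamma function, and we use the following properties \cite{Rui}. It is meromorphic, with simple zeros at $2\pi is+hs'$ for positive $s,s'\in{\mathbb Z}+\frac12$ and simple poles at the opposite points. It satisfies
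\begin{align*}
\frac{S(x+h/2)}{S(x-h/2)}=2\cosh\frac x2,\qquad\frac{S(x+\pi i)}{S(x-\pi i)}=2\cosh\frac{\pi x}\hbar,\qquad S(-x)=\overline{S(\bar x)}=\frac1{S(x)} .
\end{align*}
In horizontal strips, $(\log S)'\mp x/2h$ decays exponentially as ${\rm Re}\,x\to\pm\infty$.

The function $\Theta$ is even, and $\Theta(x+\pi i)-\Theta(x-\pi i)=\log S(x)$. Summing residues in (\ref{STheta}) gives, for ${\rm Re}\,x>0$,
\begin{align*}
\Theta(x)=-\frac{x^3}{24\pi\hbar}-\Big(\frac\pi{12\hbar}+\frac\hbar{96\pi}\Big)x+\frac{x\partial_x+\hbar\partial_\hbar-1}{2\pi}\sum_{n\geq1}\frac{e^{-nx}}{2n^2\sin(n\hbar/2)}+\sum_{n\geq1}\frac{(-1)^ne^{-2\pi nx/\hbar}}{4n\sin^2(ng/2)} .
\end{align*}
Comparison with Definition 6 shows that $J=J_0+J_1+\log\tilde\cZ$, where $J_1=-(\cE-1)\Phi/2\pi i$ and
\begin{align}
J_0=\frac1{2\pi\hbar}\sum_j\Big(ca_j^2+\frac k6a_j^3\Big)+\sum_{j,l}\Theta(a_j-m_l)-\sum_{i<j}\big(\Theta(a_{ij}+h/2)+\Theta(a_{ij}-h/2)\big).
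\label{J0}
\end{align}
Finally, put
\begin{align}
\sigma(x)=e^{(cx+kx^2/4)/h}\prod_jS(x-a_j),\qquad\mu(x)=\prod_lS(x-m_l),\qquad r(x)=\frac{\sigma(x+h/2)\,\sigma(x-h/2)}{\mu(x)} .
\end{align}
Then $\sigma(x+h/2)=P(x)\sigma(x-h/2)$ and
\begin{align}
\frac{r}{r^\sharp}=f,\qquad\frac{r(x-\pi i)}{r(x+\pi i)}=\tilde f(x):=e^{-2\pi(2c+kx)/\hbar}\ \frac{\prod_l2\cosh(\pi(x-m_l)/\hbar)}{\prod_j4\sinh^2(\pi(x-a_j)/\hbar)} .
\label{rshift}
\end{align}

\medskip
A \emph{label} is a pair $\alpha=(j,s)$ with $s\in{\mathbb Z}+\frac12$. We give $\alpha$ the sign of $s$ and put $p_\alpha=a_j+2\pi is$. The points $p_\alpha+nh$, $n\in{\mathbb Z}$, will be called \emph{lattice points}. They are dense on the lines ${\rm Re}\,x=a_j$, so we need a class of functions for which residues there make sense.

Call $\phi$ \emph{tame} if $\phi=\sum_{d\geq1}\phi_d$, where the $\phi_d$ are meromorphic and satisfy two conditions in each bounded rectangle. First, the poles of $\phi_d$ have bounded order, and lie at lattice points with $|s|,|n|\leq Cd$ or in a fixed finite set off the lines. Second, $|\phi_d|\leq C\vartheta^d(1+{\rm dist}^{-C})$, where $\vartheta<1$ and dist is the distance to these points. Sums, products, shifts by $h$ and derivatives of tame functions are tame. By (\ref{Kseries}), $K_\pm$ and $\delta K_\pm$ are tame.

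\paragraph{Lemma 17.} A tame function has an asymptotic Laurent expansion along the horizontal line through each lattice point, equal to the sum of the expansions of the $\phi_d$. With residues taken from these expansions, the residue theorem holds for rectangles whose horizontal sides lie in ${\rm Im}\,x\in\hbar{\mathbb Z}$, whose vertical sides are off the lines, and whose boundary avoids the fixed poles. If all polar parts at lattice points vanish, the function extends holomorphically across the lines.

\paragraph{Proof.} By the Diophantine condition, the lattice points with $|s|,|n|\leq Cd$ are at distance at least $C^{-1}d^{-C}$ from each other and from the lines ${\rm Im}\,x\in\hbar{\mathbb Z}$. So near a lattice point $p$, after multiplication by a fixed power of $x-p$, the series converges with all derivatives on the horizontal line through $p$. It also converges uniformly on the boundary of the rectangle, and the residues of $\phi_d$ inside have total modulus $O(\vartheta^dd^C)$. This proves the first two claims. For the third, apply the second to $\phi(x')/(x'-x)$. This represents $\phi$ as a Cauchy integral plus its polar parts at the fixed poles. \qed

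\paragraph{Lemma 18.} The tame functions $Q_+=\sigma(x-h/2)K_+$ and $Q_-=\mu K_-/\sigma(x+h/2)$ satisfy
\begin{align}
Q_\pm^\sharp+M(x-h/2)\,Q_\pm^\flat=UQ_\pm,\qquad Q_+^\sharp Q_--Q_+Q_-^\sharp=\mu .
\label{Qeq}
\end{align}
Let $p=p_\alpha+nh$, with $\alpha=(j,s)$ of sign $\pm$. Then $Q_\pm$ is regular at $p$, the function $Q_\mp$ has at most a simple pole, and
\begin{align}
\Res_pQ_\mp=u_\alpha Q_\pm(p),\qquad u_\alpha=\xi_j^{\pm1}b_\alpha,\qquad b_\alpha=\Res_{p_\alpha}r^{\mp1}.
\label{Prop}
\end{align}
Moreover $|u_\alpha|=|b_\alpha|\leq(Ce^{-2\pi L/\hbar})^{|s|}$.

\paragraph{Proof.} Equations (\ref{Qeq}) restate (\ref{Baxter}) and (\ref{W}). Let $\alpha>0$; the other case is symmetric. The poles of $K_+$, at $n\geq1$, are cancelled by zeros of $\sigma(x-h/2)$. The poles of $1/\sigma(x+h/2)$ are at $n\geq0$ and those of $K_-$ at $n<0$, so the poles of $Q_-$ are simple. As sequences in $n$, both $\Res_pQ_-$ and $Q_+(p)$ solve the same non-degenerate three-term recurrence. Their Casorati determinant is $\Res_p\mu=0$. Hence they are proportional, and $n=0$ gives the constant.

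By (\ref{rshift}), for $s>0$,
\begin{align}
b_{j,1/2}\,b_{j,-1/2}=\lim_{x\to a_j}(x-a_j)^2\tilde f(x),\qquad b_{j,\pm(s+1)}=b_{j,\pm s}\ \tilde f\big(a_j\pm2\pi i(s+\tfrac12)\big).
\label{brec}
\end{align}
The limit is $O(e^{-2\pi L/\hbar})$, and $|\tilde f(a_j+2\pi in)|\leq Ce^{-2\pi L/\hbar}|1-e^{ign}|^{-2}$ for $n\neq0$. So (\ref{Poch}) gives
\begin{align}
|b_{j,s}\,b_{j,-s'}|\leq(Ce^{-2\pi L/\hbar})^{s+s'},\qquad s,s'>0,
\label{bbound}
\end{align}
even for complex $a$. For real $a$, conjugation gives $b_{j,-s}=\overline{b_{j,s}}$ and $|\xi_j|=1$. \qed

\medskip
Put $[x]=\frac\hbar\pi\sinh\frac{\pi x}\hbar$ and ${\sf e}(x)=e^{-\pi x/\hbar}/[x]$. The function ${\sf e}$ is $h$-periodic, has residue $1$ at $0$, and vanishes as ${\rm Re}\,x\to+\infty$. Define
\begin{align}
\tau=\det(1+{\cal K}),\qquad{\cal K}_{\alpha\beta}=\begin{cases}{\sf e}(p_\alpha-p_\beta)\,u_\beta,&\alpha,\beta\ \mbox{of opposite signs},\\0,&\mbox{otherwise.}\end{cases}
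\end{align}
The numbers ${\sf e}(p_\alpha-p_\beta)$ grow at most polynomially in the labels. After conjugation by $|u_\alpha|^{1/2}$ the entries of ${\cal K}$ are therefore absolutely summable, with small sum when $L$ is large. So $1+{\cal K}$ is invertible. For complex $a$ the entries remain locally uniformly summable by (\ref{brec}), and $\tau$ is holomorphic.

\paragraph{Proposition 19.} For complex $a$ the series $\tilde\cZ$ and $\log\tilde\cZ$ converge, and
\begin{align}
e^{J_0+J_1}\,\tau=\sum_{n\in{\mathbb Z}^N,\ \sum n_j=0}\exp J(a+2\pi in),
\label{Tau}
\end{align}
with absolute convergence.

\paragraph{Proof.} For a finite set $I$ of labels, put $n_j(I)=\sum_{(j,s)\in I}\sgn s$ and
\begin{align*}
W(I)=\prod_{\alpha\in I}b_\alpha\prod_{\{\alpha,\beta\}\subset I}[p_\alpha-p_\beta]^{2\sgn\alpha\,\sgn\beta},\qquad r_I(x)=r(x)\prod_{\alpha\in I}[x-p_\alpha]^{-2\sgn\alpha}.
\end{align*}
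Expand $\tau$ in principal minors and evaluate them by Cauchy's determinant formula. This gives
\begin{align*}
\tau=\sum_{I:\ \sum n_j(I)=0}W(I)\prod_j\xi_j^{n_j(I)},
\end{align*}
which converges absolutely by Hadamard's inequality.

Call the site $p_\alpha$ \emph{occupied} if $\alpha>0$ and $\alpha\in I$, or if $\alpha<0$ and $\alpha\notin I$. Then $r_I$ has simple poles at occupied sites and simple zeros at empty ones. Filling an empty site $p$, of either sign, multiplies $W$ by $\Res_pr_I^{-1}$ and multiplies $r_I$ by $[x-p]^{-2}$. Consequently, moving a particle from $p'$ to $p$ multiplies $W$ by
\begin{align}
[p-p']^{-2}\ \Res_pr_I^{-1}\ \Res_{p'}r_I .
\label{Move}
\end{align}

\emph{The terms with $n(I)=0$.} These sets are the Maya diagrams of $N$-tuples of partitions $\lambda$. Adding a box to the $j$-th partition moves a particle from $x_\square-\pi i$ to $x_\square+\pi i$, where $x_\square=a_j+2\pi i\cdot({\rm content})$. So (\ref{Move}) equals $[2\pi i]^{-2}\lim_{x\to x_\square}(x-x_\square)^2\tilde f_\lambda(x)$, where
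\begin{align*}
\tilde f_\lambda(x)=\frac{r_I(x-\pi i)}{r_I(x+\pi i)}=\tilde f(x)\prod_{\square'\in\lambda}\Big(\frac{[x-x_{\square'}]^2}{[x-x_{\square'}+2\pi i]\,[x-x_{\square'}-2\pi i]}\Big)^2 .
\end{align*}
On the other hand, as $\epsilon\to0$ with $\epsilon_1=ig$, the ratio (\ref{Box}) tends to $-M/(4\sin^2(g/2)P_\lambda'^2)$. With the parameters of $\tilde\cZ$, the function $\Lambda M/P_\lambda^2$ evaluated at $2\pi x/\hbar+\pi i$ is exactly $\tilde f_\lambda(x)$. Since $[2\pi i]^2=-(\hbar/2\pi)^2\,4\sin^2(g/2)$, the two recursions coincide. So these terms add up to $\tilde\cZ(a)$.

They involve the $b_\alpha$ only through the products in (\ref{bbound}). Hence Hadamard's inequality gives $|\tilde\cZ-1|<1/2$ uniformly in ${\rm Im}\,a$ for large $L$, and $\log\tilde\cZ$ converges.

\emph{The terms with $n(I)=n$.} Let $I_n$ be the state in which $(j,s)$ is occupied exactly for $s<n_j$. Since $\sum n_j=0$, the difference equation of $S$ shows that $r_{I_n}$ is the function $r$ with $a$ replaced by $a+2\pi in$. By (\ref{Move}), the $W(I)$ with $n(I)=n$ therefore add up to $W(I_n)\,\tilde\cZ(a+2\pi in)$. The series $\Phi$ is invariant under $a\to a+2\pi in$, so (\ref{dPhi}) gives
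\begin{align*}
\exp\big(J_1(a+2\pi in)-J_1(a)\big)=\exp\Big(-\sum_jn_j\partial_{a_j}\Phi\Big)=\prod_j\xi_j^{n_j}.
\end{align*}
It remains to show that $W(I_n)=\exp(J_0(a+2\pi in)-J_0(a))$. Both sides are cocycles under shifts of $a$, so we may assume that $n_i=1$, $n_j=-1$, and the other entries vanish. Then
\begin{align*}
W(I_n)=[a_{ij}+2\pi i]^{-2}\ \Res_{a_i+\pi i}r^{-1}\ \Res_{a_j-\pi i}r .
\end{align*}
Put $S_2(x)=S(x+h/2)S(x-h/2)$, so that $S_2(x+\pi i)=(2\pi/\hbar)^2[x]^2S_2(x-\pi i)$. By the difference equation of $\Theta$, the terms of (\ref{J0}) other than that of the pair $\{i,j\}$ reproduce all factors of $r(a_j-\pi i)/r(a_i+\pi i)$ except $S_2(x-a_i)S_2(x-a_j)$. The remaining term contributes
\begin{align*}
\frac1{S_2(a_{ij}+\pi i)\,S_2(a_{ij}+3\pi i)}=\frac{(\hbar/2\pi)^2}{[a_{ij}+2\pi i]^2\,S_2(a_{ij}+\pi i)^2}.
\end{align*}
This is the rest of $W(I_n)$, because $\Res_{\pi i}S_2^{-1}\,\Res_{-\pi i}S_2=(\hbar/2\pi)^2$ and $S_2(-x)=1/S_2(x)$. \qed

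\medskip
We now remove the poles of $Q_\pm$. Since $1+{\cal K}$ is invertible, there is a tame $h$-periodic $2\times2$ matrix $D(x)$ whose rows satisfy
\begin{align}
D_1(x)=(1,0)-\sum_{\alpha>0}u_\alpha\,{\sf e}(x-p_\alpha)D_2(p_\alpha),\qquad D_2(x)=(0,1)-\sum_{\beta<0}u_\beta\,{\sf e}(x-p_\beta)D_1(p_\beta).
\end{align}
Its determinant has no polar parts, is bounded at both ends, and tends to $1$ at $+\infty$. So $\det D=1$ by Lemma 17 and Liouville's theorem.

\paragraph{Lemma 20.} Let $B_\alpha=(D'D^{-1})_{21}$ for $\alpha>0$ and $B_\alpha=(D'D^{-1})_{12}$ for $\alpha<0$. Then
\begin{align}
\delta\log\tau=\sum_\alpha\big(\delta u_\alpha\,B_\alpha(p_\alpha)+u_\alpha\,\delta p_\alpha\,B_\alpha'(p_\alpha)\big).
\label{dtau}
\end{align}

\paragraph{Proof.} By symmetry it suffices to vary $u_\alpha,p_\alpha$ with $\alpha>0$, keeping the other data fixed. Introduce the column ${\sf c}(x)=({\sf e}(p_\beta-x))_{\beta<0}$, the row ${\sf r}(x)=({\sf e}(x-p_\beta)u_\beta)_{\beta<0}$, and ${\sf T}=\sum_{\alpha>0}u_\alpha{\sf c}(p_\alpha){\sf r}(p_\alpha)$. Then $\tau=\det(1-{\sf T})$. So the variation has the form (\ref{dtau}) with $-{\sf r}(x)(1-{\sf T})^{-1}{\sf c}(x)$ in place of $B_\alpha(x)$.

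To identify this function, take $x'$ off the lines and let $(\phi_1,\phi_2)$ be the first column of ${\sf e}(x-x')D(x)D(x')^{-1}$. It obeys the same residue conditions as $D$, has an extra pole at $x'$ with residue $(1,0)$, and vanishes at $+\infty$. By Lemma 17 and Liouville's theorem,
\begin{align*}
\phi_1(x)={\sf e}(x-x')-\sum_{\alpha>0}u_\alpha{\sf e}(x-p_\alpha)\phi_2(p_\alpha),\qquad\phi_2(x)=-\sum_{\beta<0}u_\beta{\sf e}(x-p_\beta)\phi_1(p_\beta).
\end{align*}
Hence $\phi_2(x)=-{\sf r}(x)(1-{\sf T})^{-1}{\sf c}(x')$. At $x=x'$ the left side is $(D'D^{-1})_{21}$. \qed

\paragraph{Proposition 21.} Let $(\psi_+,\psi_-)=(Q_+,Q_-)D$. The operator $O^{-1}$ at $\kappa=\kappa(a)$ has the kernel
\begin{align}
{\cal R}(x,x')=\frac i{2\hbar}\ \frac{\psi_+(x)\psi_-(x')-\psi_-(x)\psi_+(x')}{\mu(x')\,\sinh(\pi(x-x')/\hbar)} .
\label{Kernel}
\end{align}
The operators in (\ref{Xi}) are of trace class, and
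\begin{align}
\delta\log\Xi=-\frac1{2\pi i}\int_{\mathbb R}\omega_\psi\,dx,\qquad\omega_\psi=\frac{\delta U}\mu\,(\psi_+'\psi_--\psi_-'\psi_+).
\label{Trace}
\end{align}

\paragraph{Proof.} By (\ref{Prop}) the polar parts of $\psi_\pm$ at lattice points cancel. So $\psi_\pm$ are meromorphic, with no poles other than those of $\mu$. They satisfy both equations (\ref{Qeq}), since $D$ is periodic with determinant $1$. The functions $K_\pm$ and $D$ are holomorphic in $e^{\mp x}$ and $e^{\mp2\pi x/\hbar}$, respectively, near the two ends. Hence for large real $x$ and bounded real $\theta$,
\begin{align*}
|\psi_\pm(x+i\hbar\theta)|\leq C\big(P(x)^{\theta-1/2}+M(x)^\theta P(x)^{-\theta-1/2}\big).
\end{align*}
As $M/P^2\to0$, the functions $\psi_\pm$ are bounded in $|{\rm Im}\,x|\leq\hbar/2$. Also $U^{1/2}\psi_\pm$ and $M(x)^{1/2}\psi_\pm(x-h/2)$ are bounded on ${\mathbb R}$.

Let $\phi\in C_c^\infty({\mathbb R})$ and $\phi_1={\cal R}\phi$. The denominator in (\ref{Kernel}) supplies exponential decay, so $\phi_1$ lies in the form domain. Both $\phi_1(x)$ for $0\leq{\rm Im}\,x<\hbar$ and $M(x+h/2)\phi_1(x)$ for $-\hbar<{\rm Im}\,x\leq0$ are holomorphic, because $M(x+h/2)\mu=\mu^\sharp$. They have boundary values given by the Plemelj formula, and
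\begin{align*}
\phi_1(x+h-i0)+M(x-h/2)\,\phi_1(x-h+i0)+U(x)\phi_1(x)=\phi(x).
\end{align*}
Indeed, the hyperbolic sine changes sign under $x\to x\pm h$. So the principal values cancel by the first equation (\ref{Qeq}), and each of the two delta terms gives $\phi/2$ by the second.

Pair this identity with $e^{-\varepsilon x^2}\phi_2$, where $\phi_2$ is in the form domain. Shift the contours by $\pm h/2$ and let $\varepsilon\to0$. The result is $O\phi_1=\phi$ in the sense of forms, which proves (\ref{Kernel}).

On the diagonal ${\cal R}(x,x)=O((1+|x|)/P(x))$, and $V_j/P$ decays exponentially. Thus $V_j^{1/2}O^{-1}V_j^{1/2}$ is a positive operator with a continuous kernel and integrable diagonal. It is therefore of trace class, with trace $\int V_j{\cal R}(x,x)dx$ \cite[Theorem 2.12]{Simon}. The forms of $O$ and $O_0$ are comparable, so the operators in (\ref{Xi}) are of trace class too. Finally $\partial_{\kappa_j}\log\Xi=\tr V_j^{1/2}O^{-1}V_j^{1/2}$, which gives (\ref{Trace}). \qed

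\medskip
Let $\omega_Q$ be defined like $\omega_\psi$, with $Q_\pm$ in place of $\psi_\pm$:
\begin{align}
\omega_Q=\frac{\delta U}P\big(K_+'K_--K_+K_-'+K_+K_-(\log r)'\big).
\label{omegaQ}
\end{align}
All poles in what follows have the form $a_j+2\pi is+nh$ or $m_l+2\pi is+(n+\frac12)h$. Call a pole \emph{misplaced} if its imaginary part and $s$ have opposite signs, and put
\begin{align*}
\int_\Gamma\phi=\int_{\mathbb R}\phi\,dx+2\pi i\sum_{\rm misplaced}\sgn s\ \Res\phi .
\end{align*}
If there are finitely many misplaced poles, this is the integral over a contour passing below the poles with $s>0$ and above those with $s<0$. A shift by $h$ preserves $s$, so it changes the integral only by terms at infinity.

\paragraph{Proposition 22.} One has $-\frac1{2\pi i}\int_\Gamma\omega_Q=\delta(J_0+J_1)$.

\paragraph{Proof.} The function $(\log r)'$ has no misplaced poles. So the coefficient of $\Lambda^d$ in (\ref{omegaQ}) has $O(d^2)$ of them, all at lattice points with $|s|,|n|\leq Cd$. At these points the derivatives of $\log r$ are bounded by powers of $d$, by (\ref{rshift}). By Proposition 15 the sum of the residues over all $d$ converges absolutely, and so does the sum of the integrals over ${\mathbb R}$. We may therefore compute order by order in $\Lambda$.

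\emph{Step 1.} Put $\Omega=\log r+\ell_+-\ell_-$ and $\theta=\delta\log(PR)=\delta\log P+\delta\ell_+^\sharp-\delta\ell_+$. The latter vanishes at $X=0,\infty$. Varying $U=PR+\Lambda M(x-h/2)/(PR)^\flat$ gives
\begin{align*}
\omega_Q=\big((1+Y)\theta-(Y\theta)^\flat\big)\,\Omega' .
\end{align*}
Since $\exp(\Omega^\sharp-\Omega)=\Lambda(1+Y)/Y$, we have $-Y(\Omega^\sharp-\Omega)'=\rho'$. Shifting the last term by $h$, we obtain
\begin{align}
\int_\Gamma\omega_Q=\int_\Gamma\theta\,(\Omega+\rho)'=\int_\Gamma\big(\delta\log P+\delta\ell_+^\sharp-\delta\ell_+\big)\big(\log r+\ell_++\ell_+^\sharp\big)' .
\label{Abel}
\end{align}

\emph{Step 2.} The term of order zero is $\int_{\mathbb R}\delta\log P\,(\log r)'dx$. Here $\delta\log P=-\frac12\sum_j\delta a_j\tanh\frac{x-a_j}2$ and $\sum\delta a_j=0$. So for polynomially bounded $\phi$ we have $\int\phi\,\delta\log P\,dx=\sum_j\delta a_j\,\hat\phi(a_j)$, where $\hat\phi$ is any primitive of the convolution of $\phi$ with $1/(4\cosh^2(x/2))$.

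This convolution fixes linear functions and multiplies $e^{ipx}$ by $\pi p/\sinh\pi p$. By (\ref{STheta}) it sends $(\log S)'$ to $2\pi i\Theta''$. Insert the definition of $r$ and use that $\Theta'$ is odd. The term of order zero is then $-2\pi i\,\delta J_0$.

\emph{Step 3.} Put $w=x-\pi i$. For $\phi$ rational in $X$, finite at $0$ and vanishing at $\infty$, cut $\Gamma$ at ${\rm Re}\,x=-B$ and define
\begin{align}
\int^{\rm reg}\phi=\lim_{B\to\infty}\Big(\int_{\Gamma,\ {\rm Re}\,x>-B}\phi-B\,\phi|_{X=0}\Big)=-\sum_{s=1/2}\Res\,w\phi .
\label{Reg}
\end{align}
The second equality comes from integrating $w\phi$ around the region between $\Gamma$ and $\Gamma+2\pi i$. As ${\rm Re}\,x\to-\infty$ we have $\log r-\log r^\sharp=v=v_0+v_1x+o(1)$, where
\begin{align*}
v_1=N-k-N_f/2,\qquad v_0=-2c+\tfrac12\sum_lm_l+\tfrac12v_1h .
\end{align*}
Shifts by $h$ and integration by parts turn the three remaining terms of (\ref{Abel}) into
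\begin{align*}
\int_\Gamma\delta\log P\,(\ell_++\ell_+^\sharp)'&=\int_\Gamma\ell_+^\sharp\,\delta v',\\
\int_\Gamma(\delta\ell_+^\sharp-\delta\ell_+)(\log r)'&=\int^{\rm reg}\delta\ell_+^\sharp\,v'+v_0\,\delta\ell_0,\\
\int_\Gamma(\delta\ell_+^\sharp-\delta\ell_+)(\ell_++\ell_+^\sharp)'&=\delta\int_\Gamma\ell_+^\sharp\ell_+'+\ell_0\,\delta\ell_0 .
\end{align*}
In the second line the shift produces the boundary term $-\int_{-B}^{-B+h}\delta\ell_+(\log r)'dx=(v_0-v_1B)\delta\ell_0+o(1)$. The sum of the three lines is $\delta{\cal M}$, with
\begin{align*}
{\cal M}=\int^{\rm reg}\ell_+^\sharp(v+\ell_+)'+v_0\ell_0+\tfrac12\ell_0^2 .
\end{align*}

\emph{Step 4.} We show that ${\cal M}=(\cE-1)\Phi$. The positions of the zeros and poles of $f$ with $s=1/2$, measured in $w$, are homogeneous linear functions of $a,m,h$. So $wv'+\cE v$ is regular at all of them. Moreover $\cE v$ is rational in $X$, with value $v_0$ at $X=0$.

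Apply (\ref{Reg}) to ${\cal M}$. At the poles not counted by $\langle\cdot\rangle$, the function $w\ell_+^\sharp(v+\ell_+)'$ has the same residues as $-\ell_+^\sharp\cE v$. By the first residue rule their sum is $v_0\ell_0+\langle\ell_+^\sharp\cE v\rangle$. Hence
\begin{align}
{\cal M}=-\langle w\,\ell_+^\sharp(v+\ell_+)'\rangle-\langle\ell_+^\sharp\,\cE v\rangle+\tfrac12\ell_0^2 .
\label{M1}
\end{align}
On the other hand, $\Li_2(-Y)'=-\rho\,(v+\ell_++\ell_-^\sharp)'$, and integration by parts gives
\begin{align*}
\langle\Li_2(-Y)\rangle&=\langle w\,\ell_+^\sharp(v+\ell_+)'\rangle+\langle w\,\ell_-v'\rangle+\langle w\,\ell_-\ell_+'\rangle+\langle w\,(\ell_+\ell_-')^\sharp\rangle\\
&=\langle w\,\ell_+^\sharp(v+\ell_+)'\rangle-\langle\ell_-\,\cE v\rangle-\langle\ell_+\ell_-\rangle-h\langle\ell_+\ell_-'\rangle .
\end{align*}
Substituting this into (\ref{M1}) and using Lemma 14, we find ${\cal M}=-\Phi+\cE\Phi=-2\pi iJ_1$. \qed

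\paragraph{Proof of Theorem 8.} Convergence follows from Propositions 15 and 19. To prove the identity we compare $\omega_\psi$ with $\omega_Q$. Let
\begin{align*}
\cQ=\begin{pmatrix}Q_+&Q_-\\Q_+^\flat&Q_-^\flat\end{pmatrix},\qquad{\cal L}=\begin{pmatrix}U&-M(x-h/2)\\1&0\end{pmatrix},\qquad{\cal N}=\cQ^{-1}\delta\cQ,\qquad\eta=\tr({\cal N}D'D^{-1}).
\end{align*}
Then $\cQ^\sharp={\cal L}\cQ$ and $\det\cQ=\mu^\flat$. A direct computation gives $\omega_Q=\tr({\cal L}^{-1}\delta{\cal L}\,\cQ'\cQ^{-1})$, and the same formula with $\cQ D$ in place of $\cQ$ gives $\omega_\psi$. Since $\cQ^{-1}{\cal L}^{-1}\delta{\cal L}\,\cQ={\cal N}^\sharp-{\cal N}$, we obtain
\begin{align}
\omega_\psi=\omega_Q+\eta^\sharp-\eta .
\label{Gauge}
\end{align}

The entries of ${\cal N}$ are polynomials in $K_\pm$, $f$, $\delta\log\sigma$ and their shifts and variations, multiplied by $1/r$ in the case of ${\cal N}_{12}$ and by $r^\flat$ in the case of ${\cal N}_{21}$. So in the strip $0\leq{\rm Im}\,x\leq\hbar$ they have poles only at lattice points and grow at most linearly. As $D'$ decays exponentially at both ends, so does $\eta$.

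Let $\eta_{\alpha,n}$ be the residue of $\eta$ at $p_\alpha+nh$, and let $n(\alpha)$ be the unique $n$ for which this point is in the strip. By Lemma 17,
\begin{align*}
\int_{\mathbb R}\omega_\psi=\int_{\mathbb R}\omega_Q-2\pi i\sum_\alpha\eta_{\alpha,n(\alpha)} .
\end{align*}
As $\omega_\psi$ is regular at lattice points, (\ref{Gauge}) shows that the residue of $\omega_Q$ at $p_\alpha+nh$ is $\eta_{\alpha,n}-\eta_{\alpha,n+1}$. The sum over the misplaced poles with a given $\alpha$ therefore telescopes, and
\begin{align}
\int_{\mathbb R}\omega_\psi=\int_\Gamma\omega_Q-2\pi i\sum_{\alpha>0}\lim_{n\to-\infty}\eta_{\alpha,n}-2\pi i\sum_{\alpha<0}\lim_{n\to+\infty}\eta_{\alpha,n}.
\label{Telescope}
\end{align}

To find the limits, let $\alpha>0$ and $p=p_\alpha+nh$, and put
\begin{align*}
E=\begin{pmatrix}1&-u_\alpha/(x-p)\\0&1\end{pmatrix},\qquad\hat\cQ=\cQ E,\qquad\hat D=E^{-1}D .
\end{align*}
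Both $\hat\cQ$ and $\hat D$ are regular and invertible at $p$. They have the same first column as $\cQ$ and the same second row as $D$, respectively. Since $\tr(\delta E\,E^{-1}E'E^{-1})=0$,
\begin{align*}
\eta=\tr(\hat\cQ^{-1}\delta\hat\cQ\,E^{-1}E')-\tr(E^{-1}\delta E\,\hat D'\hat D^{-1})+\mbox{regular}.
\end{align*}
Taking the residue,
\begin{align*}
\eta_{\alpha,n}=u_\alpha\,{\cal N}_{21}'(p)+\delta u_\alpha\,B_\alpha(p_\alpha)+u_\alpha\,\delta p_\alpha\,B_\alpha'(p_\alpha).
\end{align*}
Here ${\cal N}_{21}=r^\flat\big(K_+\delta K_+^\flat-K_+^\flat\delta K_+-K_+K_+^\flat\,\delta\log P^\flat\big)$. As $n\to-\infty$, the bracket, its derivative and $(\log r^\flat)'$ are polynomially bounded at $p$. By $r=fr^\sharp$ and (\ref{Poch}), $r^\flat(p)=O((Ce^{-L})^{|n|})$. So the first term tends to zero. The case $\alpha<0$ is the same, with ${\cal N}_{12}$, $1/r$ and $n\to+\infty$.

By Lemma 20 the limits in (\ref{Telescope}) add up to $\delta\log\tau$. Together with Propositions 21 and 22 this gives
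\begin{align}
\delta\log\Xi=\delta\,(J_0+J_1+\log\tau).
\end{align}
The functions $\Xi$, $J_0$, $J_1$ and $\tau$ are continuous across the real hyperplanes $a_j=m_l$, and $\cD_L$ is convex for fixed $c,m$. Hence $\Xi=e^Ae^{J_0+J_1}\tau$ for real $a$, with a single constant $A$. Both sides are holomorphic, so the identity extends to complex $a$ with ${\rm Re}\,a_j\neq m_l$. Proposition 19 turns it into (\ref{Main}). \qed

\section{Conclusion}

The two halves of the grand potential have different origins in this proof. The NS half belongs to the solutions $Q_\pm$, which are built from series in $e^x$. The non-stationary equation identifies it, because one step in time multiplies the partition function by the ratio of the values of $K_+$ at the two ends of the curve. The ordinary topological string belongs to the periodic matrix $D$, a function of $e^{2\pi x/\hbar}$ that the difference equation itself does not see. It is fixed by requiring the solutions to be regular, and the sum over $n$ counts the charges of the poles that are removed.

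The derivative $\hbar\partial_\hbar$ in the grand potential also receives an explanation. The trace of the resolvent reduces to the integral of a rational function of $e^x$, and formula (\ref{Reg}) weights each residue by the position $a_j+nh$ of its pole. The first summand gives the derivative with respect to $a_j$, and the second gives the derivative with respect to $\hbar$.

Three things remain outside our result. First, we do not treat rational or Liouville $\hbar/2\pi$. At rational values the two halves of $J$ have poles that cancel \cite{HMMO}, and passing to the limit would need estimates uniform in $\hbar$, whereas our $L$ depends on the Diophantine constants. Second, we do not treat polygons of larger width, nor those whose middle row does not end in vertices, such as local ${\mathbb P}^2$ and the resolved ${\mathbb C}^3/{\mathbb Z}_5$ orbifold. The latter two are limits of $Y^{N,N-1}$ taken through a flop, which leaves the region $\cD_L$. Third, the constant $A$ is determined by $\Xi(0)=1$, but we do not give a closed formula for it.

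A further question concerns the explicit solutions $\psi_\pm$. It is natural to expect that the entries of $D$ are sums of the wavefunctions $\Psi[H(X)^{\pm1}]$ at $t=q^{-1}$ and dual coupling. In that case both factors in $\psi=QD$ would be specializations of one non-stationary function, and one would obtain an open string version of Theorem 8.

\end{document}
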